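\documentclass[11pt]{article}

\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}

\newenvironment{proof}{\addvspace{\medskipamount}\par\noindent{\it Proof}.}
{\unskip\nobreak\hfill$\Box$\par\addvspace{\medskipamount}}

\numberwithin{equation}{section}

\newcommand{\M}{\mathbb M}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}

\title{Entropy production and persistence of the doubling property on Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that on a closed Riemannian manifold with nonnegative Ricci curvature, volume doubling at a single scale propagates to all larger scales, with constants that do not depend on the dimension. Outside a set of normalized volume at most $1/(10k)$, a point at which the doubling ratio is at most $e^k$ at a given radius has doubling ratio at most $e^{Ck}$ at every larger radius. Here $k\ge1$ is arbitrary and $C$ is absolute. The theorem holds as well for a nonnegative Bakry-\'Emery tensor. In that setting we obtain an inequality of Bishop-Gromov type, at all radii and at most points, with no assumption on the potential. The proofs rest on an estimate for the gradient, with respect to the pole, of the entropy production of the heat kernel.
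\end{abstract}

\section{Introduction}\label{S:intro}

Much of the analysis that is available under a lower Ricci bound starts from the doubling of volume. Let $V(x,r)$ be the volume of the geodesic ball $B(x,r)$, and let us call
\[
D(x,r)=\ln\frac{V(x,2r)}{V(x,r)}
\]
the doubling exponent at the point $x$ and at the scale $r$. On a complete $n$-dimensional manifold $\M$ with $\Ric\ge0$, the theorem of Bishop and Gromov gives
\begin{equation}\label{BGr}
D(x,r)\le n\ln 2 .
\end{equation}
There is a parabolic counterpart. If $p_t$ is the heat kernel, an integration of the inequality of Li and Yau \cite{LY} yields
\begin{equation}\label{LYint}
\delta_t(x)\overset{def}{=}2t\int_\M|\nabla_y\ln p_t(x,y)|^2\,p_t(x,y)\,d\mu(y)\le n .
\end{equation}
The function $\delta_t$ is the scale invariant entropy production of the heat kernel, and $\frac12\delta_t$ is the energy term in Perelman's entropy, see \cite{Per}, \cite{Ni}. Baudoin and Garofalo \cite{BG} showed that a bound $D\le C(n)$ can be extracted from entropy inequalities alone, and with Bonnefont \cite{BBG} they carried this approach over to a class of sub-Riemannian manifolds.

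In all these results the dimension is part of the data, and in two situations this is a real limitation. First, a manifold of very large dimension may look low dimensional at some scale. It is natural to expect that it will not look more complicated from further away, but \eqref{BGr} is silent on this point. Second, if the volume is multiplied by a weight $e^{-U}$ and one only knows that $\Ric+\nabla^2U\ge0$, then \eqref{BGr} and \eqref{LYint} fail. The volume comparison theorems of Wei and Wylie \cite{WW} involve bounds on $U$ or on its gradient.

Our aim is to show that the dimension can be removed from the theory, and replaced by the doubling exponent observed at any one scale. Let $\M$ be closed, let $d\mu=e^{-U}d\mathrm{vol}$ be a probability measure with $\Ric+\nabla^2U\ge0$, and let volumes be computed with $\mu$. We prove in Theorem \ref{T:main} that, with an absolute constant $C$, one has for all $r>0$ and $k\ge1$
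\begin{equation}\label{main}
\mu\Big\{x:\ D(x,r)\le k\ \text{ and }\ \sup_{R\ge r}D(x,R)>Ck\Big\}\le\frac1{10k}.
\end{equation}
One exceptional set serves for all the radii $R$, and Example \ref{E:ellipsoid} shows that it cannot be dispensed with. To our knowledge \eqref{main} is new already when $U$ is constant. For an arbitrary $U$ we also prove, in Theorem \ref{T:BE}, that
\begin{equation}\label{mainBE}
\mu\Big\{x:\ \sup_{R>0}D(x,R)>C(n+\lambda)\Big\}\le e^{-\lambda},\qquad\lambda\ge0 .
\end{equation}
Thus \eqref{BGr} survives at most points, up to an absolute factor, whatever the potential.

Statements of this type are known in the presence of a group structure. Breuillard and Tointon \cite{BT} proved that in a Cayley graph doubling at one sufficiently large scale implies doubling at all larger scales. On a flat torus $D$ is nonincreasing in $r$, as one sees by applying a theorem of Cordero-Erausquin and Rotem \cite{CR} to the Voronoi cell. In \eqref{main} no symmetry is present, and curvature takes its place.

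The closest earlier work in method concerns the dependence of the heat kernel on its pole. The Fisher information with respect to the pole was used by Bamler \cite{Bam} and by Chow and Koirala \cite{CK} for the Ricci flow, and by Ge \cite{Ge} in his solution of Gromov's volume growth problem. The corresponding Wasserstein metric was introduced by Gigli and Mantegazza \cite{GM}. Lemmas \ref{L:fisher} and \ref{L:GM} belong to this circle of ideas, and we claim no novelty for them. They imply that the mean value of $\delta_t$ is nonincreasing. A bound for the mean at each time does not, however, control a given point at all times. The new ingredient is Theorem \ref{T:variational}, which shows that $\delta_t(x)$ can vary with $x$ only at the expense of a decrease of the Gigli-Mantegazza metric. It leads to a concentration inequality and to a maximal inequality for $\delta_t$, both free of the dimension, and \eqref{main} follows from these.

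We should say what is not achieved. We only treat closed manifolds and the lower bound zero, our constants are very far from optimal, and we do not address the sub-Riemannian setting of \cite{BBG}. On the other hand, \eqref{main} has as a consequence a precompactness theorem for sequences of manifolds of unbounded dimension, see Corollary \ref{C:compact}.

\section{Gradient estimates for the entropy production}\label{S:gradient}

Throughout the paper $(\M,g)$ is a closed connected Riemannian manifold of dimension $n\ge1$, and $d\mu=e^{-U}d\mathrm{vol}$ is a probability measure with $U$ smooth. The operator $L=\Delta-\langle\nabla U,\nabla\,\cdot\,\rangle$ is symmetric with respect to $\mu$. We write $P_t=e^{tL}$, and $p_t(x,y)$ for its kernel with respect to $\mu$, which is smooth, positive and symmetric for $t>0$. Integrals are taken over $\M$ with respect to $\mu$, unless otherwise indicated.

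\subsection{The curvature condition}

We set $\Gamma(f,h)=\langle\nabla f,\nabla h\rangle$ and
\[
\Gamma_2(f,h)=\frac12\big[L\Gamma(f,h)-\Gamma(f,Lh)-\Gamma(h,Lf)\big],
\]
and we abbreviate $\Gamma(f)=\Gamma(f,f)$, $\Gamma_2(f)=\Gamma_2(f,f)$. From now on we assume that
\begin{equation}\label{CD}
\Ric+\nabla^2U\ge0 .
\end{equation}
By Bochner's formula, this is the condition $\mathbf{CD}(0,\infty)$: $\Gamma_2(f)\ge0$ for all smooth $f$. We recall the consequences of \eqref{CD} that will be used. The first ones are the following semigroup inequalities, see \cite[Theorem 4.7.2]{BGL}:
\begin{equation}\label{grad}
\Gamma(P_tf)\le P_t\Gamma(f),
\end{equation}
\begin{equation}\label{poinc}
2t\,\Gamma(P_tf)\le P_t(f^2)-(P_tf)^2\le2t\,P_t\Gamma(f).
\end{equation}

The others are only needed in Section \ref{S:doubling}. Let $W$ be the quadratic Wasserstein distance, and let $\Ent(f\mu)=\int f\ln f$. For $x\in\M$ we put $\mu^x_t=p_t(x,\cdot)\mu$, we let $\mu_0^x$ be the Dirac mass at $x$, and we define
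\[
S_t(x)=\Ent(\mu_t^x),\qquad I_t(x)=\int\Gamma\big(\ln p_t(x,\cdot)\big)\,d\mu^x_t,\qquad\delta_t(x)=2tI_t(x).
\]
For every probability measure $\nu$ of finite entropy, and for $0\le s<t$, one has
\begin{align}
W(\mu^x_s,\mu^x_t)&\le\int_s^t\sqrt{I_u(x)}\,du,\label{speed}\\
S_t(x)-\Ent(\nu)&\le W(\mu^x_t,\nu)\sqrt{I_t(x)},\label{HWI}\\
W(\mu^x_t,\nu)^2-W(\mu_0^x,\nu)^2&\le2\int_0^t\big(\Ent(\nu)-S_u(x)\big)du.\label{EVI}
\end{align}
Here \eqref{HWI} is the HWI inequality, see \cite[Chapter 20]{V}, whereas \eqref{speed} and \eqref{EVI} express that the heat flow is the gradient flow of the convex functional $\Ent$, see \cite{AGS}. Lastly, we have the Brunn-Minkowski inequality, see \cite[Chapter 18]{V}: if $A_0,A_1,Z$ are balls, $0<s<1$, and $\gamma(s)\in Z$ for every minimizing geodesic $\gamma:[0,1]\to\M$ from $A_0$ to $A_1$, then
\begin{equation}\label{BM}
\mu(Z)\ge\mu(A_0)^{1-s}\mu(A_1)^s .
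\end{equation}

\subsection{The main variational inequality}

We fix $x\in\M$ and $v\in T_x\M$, and we consider the following functions of $(t,y)$:
\[
p=p_t(x,y),\qquad\ell=\ln p,\qquad q=\langle v,\nabla_xp_t(x,y)\rangle .
\]
Both $p$ and $q$ solve the heat equation, and $\int q=0$. The usual differentiation of the entropy gives
\begin{equation}\label{deB}
\partial_tS_t=-I_t,\qquad\partial_tI_t(x)=-2\int\Gamma_2(\ell)\,p\le0 .
\end{equation}
Along with $I_t$ we need the Fisher information with respect to the pole,
\[
J_t(x)=\int\frac{|\nabla_xp_t(x,y)|^2}{p_t(x,y)}\,d\mu(y).
\]

\begin{lemma}\label{L:fisher}
For every $x$ the function $t\mapsto2tJ_t(x)$ is nonincreasing and bounded by $n$. Furthermore,
\begin{equation}\label{IJ}
I_t=J_t-LS_t .
\end{equation}
\end{lemma}

\begin{proof}
The function $f=q/p$ has mean zero for $\mu^x_t$. By the right-hand inequality in \eqref{poinc},
\[
\frac d{dt}\int\frac{q^2}p=-2\int\Gamma(f)\,p\le-\frac1t\int\frac{q^2}p .
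\]
Moreover $\langle v,\nabla P_tf(x)\rangle=\int q^2/p=P_t(f^2)(x)$, and so the left-hand inequality gives $2t\int q^2/p\le|v|^2$. We obtain the first assertion by letting $v$ run through an orthonormal basis. For \eqref{IJ}, we integrate in $y$ the identity
\[
L_x(p\ln p)=\partial_t(p\ln p)+|\nabla_xp|^2/p .
\]
\end{proof}

Since $\int q=0$, there is a unique smooth function $\varphi$ with $\int\varphi=0$ such that
\begin{equation}\label{phi}
\int\Gamma(\varphi,f)\,p=\int f\,q\qquad\text{for all }f\in C^\infty(\M).
\end{equation}
It depends linearly on $v$, and smoothly on $(t,x)$. The Gigli-Mantegazza metric is the quadratic form
\begin{equation}\label{gt}
g_t(v,v)=\int\Gamma(\varphi)\,p=\max_{f\in C^\infty(\M)}\Big\{2\langle v,\nabla P_tf(x)\rangle-P_t\Gamma(f)(x)\Big\}.
\end{equation}

\begin{lemma}\label{L:GM}
We have $g_t\le g$, $\tr g_t\le2tJ_t$, and
\begin{equation}\label{dgt}
\partial_tg_t(v,v)=-2\int\Gamma_2(\varphi)\,p\le0 .
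\end{equation}
\end{lemma}

\begin{proof}
Notice that $g_t(v,v)=\int\varphi q=\langle v,\nabla P_t\varphi(x)\rangle$. By \eqref{grad}, this is at most $|v|\,g_t(v,v)^{1/2}$. By the Cauchy-Schwarz inequality and \eqref{poinc}, it is also at most $(2t\,g_t(v,v)\int q^2/p)^{1/2}$. The two bounds follow. Next, the expression $2\int fq-\int\Gamma(f)p$ is stationary at $f=\varphi$, and therefore
\[
\partial_tg_t(v,v)=2\int(L\varphi)\,q-\int\big(L\Gamma(\varphi)\big)p=\int\big(2\Gamma(\varphi,L\varphi)-L\Gamma(\varphi)\big)p,
\]
which is \eqref{dgt}.
\end{proof}

We now come to the estimate on which the paper is based.

\begin{theorem}\label{T:variational}
For every $t>0$ and every tangent vector $v$ one has
\begin{align}
\langle v,\nabla S_t\rangle^2&\le g_t(v,v)\,I_t,\label{gradS}\\
\langle v,\nabla I_t\rangle^2&\le\big(-\partial_tg_t(v,v)\big)\big(-\partial_tI_t\big).\label{gradI}
\end{align}
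\end{theorem}

\begin{proof}
By \eqref{phi} we have $\langle v,\nabla S_t\rangle=\int\ell\,q=\int\Gamma(\varphi,\ell)\,p$, and \eqref{gradS} follows. Let us put $m=Lp/p=L\ell+\Gamma(\ell)$. Differentiating $I_t$ with respect to $x$, and using \eqref{phi}, we find
\begin{align*}
\langle v,\nabla I_t\rangle&=\int\Gamma(\ell)\,q+2\int\Gamma(p,q/p)=\int\big(\Gamma(\ell)-2m\big)q\\
&=-\int\Gamma(\varphi,L\ell+m)\,p .
\end{align*}
On the other hand,
\[
2\int\Gamma_2(\varphi,\ell)\,p=\int\Gamma(\varphi,\ell)\,mp-\int\Gamma(\varphi,L\ell)\,p-\int\Gamma(L\varphi,p),
\]
and the last integral is equal to
\[
\int\Gamma(\varphi,mp)=\int\Gamma(\varphi,\ell)\,mp+\int\Gamma(\varphi,m)\,p .
\]
We thus reach the identity
\[
\langle v,\nabla I_t\rangle=2\int\Gamma_2(\varphi,\ell)\,p .
\]
The bilinear form $\int\Gamma_2(\cdot,\cdot)\,p$ is nonnegative. The Cauchy-Schwarz inequality, together with \eqref{deB} and \eqref{dgt}, gives \eqref{gradI}.
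\end{proof}

\subsection{Time averages}

In order to dispose of the time derivatives in \eqref{gradI}, we average. For $\tau,t>0$ we define
\[
N_{\tau,t}=\frac4{t^2}\int_0^ts^2I_{\tau+s}\,ds,\quad K_{\tau,t}=\frac4{t^2}\int_0^ts^2J_{\tau+s}\,ds,\quad\Sigma_{\tau,t}=\frac4{t^2}\int_0^ts^2S_{\tau+s}\,ds,
\]
and also
\[
h_{\tau,t}=\sqrt{N_{\tau,t}},\qquad Q_{\tau,t}=\frac1t\int_0^ts\,(-\partial_sg_{\tau+s})\,ds .
\]
These objects are smooth on $\M$. Indeed $N_{\tau,t}>0$, because $p_s(x,\cdot)$ is never constant. From \eqref{IJ} and from the monotonicity of $I_s$ and of $sJ_s$ we get
\begin{equation}\label{NK}
N_{\tau,t}=K_{\tau,t}-L\Sigma_{\tau,t},
\end{equation}
\begin{equation}\label{compare}
\frac43\,tI_{\tau+t}\le N_{\tau,t}\le\frac43\,tI_\tau,\qquad\frac43\,tJ_{\tau+t}\le K_{\tau,t}\le2\tau J_\tau\le n .
\end{equation}
Lemma \ref{L:GM} and Fubini's theorem give
\begin{equation}\label{carleson}
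0\le Q_{\tau,t}\le g-g_{\tau+t},\qquad\int_0^\infty\tr Q_{\tau,t}\,\frac{dt}t\le\tr g_\tau\le2\tau J_\tau .
\end{equation}

\begin{proposition}\label{P:averages}
For every tangent vector $v$ one has
\[
t\,\langle v,\nabla h_{\tau,t}\rangle^2\le3\,Q_{\tau,t}(v,v).
\]
Moreover, $\Gamma(\Sigma_{\tau,t})\le\frac43\,tN_{\tau,t}$.
\end{proposition}

\begin{proof}
An integration by parts shows that
\[
\int_0^ts^3(-\partial_sI_{\tau+s})\,ds\le3\int_0^ts^2I_{\tau+s}\,ds=\frac34t^2N_{\tau,t}.
\]
Hence, by \eqref{gradI} and the Cauchy-Schwarz inequality,
\[
\langle v,\nabla N_{\tau,t}\rangle^2\le\frac{16}{t^4}\cdot tQ_{\tau,t}(v,v)\cdot\frac34t^2N_{\tau,t}=\frac{12}t\,Q_{\tau,t}(v,v)N_{\tau,t}.
\]
This is the first claim. Since $|\nabla S_s|^2\le I_s$ by \eqref{gradS}, we obtain in the same way
\[
\Gamma(\Sigma_{\tau,t})\le\frac{16}{t^4}\cdot\frac{t^3}3\cdot\frac{t^2N_{\tau,t}}4=\frac43\,tN_{\tau,t}.
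\]
\end{proof}

\subsection{Concentration of the entropy production}

The next result says that, at each scale, the dimension seen by the heat kernel is nearly the same at most points: its square root has bounded variance. It may be compared with the constancy of the dimension of Ricci limit spaces, proved by Colding and Naber \cite{CN}. The proof uses H\"ormander's duality argument, in the way it is applied to variance bounds for convex measures, see for instance \cite{Ng}.

\begin{theorem}\label{T:variance}
For all $\tau,t>0$ one has
\[
\Var_\mu(h_{\tau,t})\le6\Big(1+\frac\tau t\Big).
\]
\end{theorem}

\begin{proof}
We write $h=h_{\tau,t}$ and $T=\tau+t$, and we solve $-Lu=h-\int h$. In \eqref{gt} we choose $v=\nabla u(x)$ and $f=u$, and we integrate with respect to $x$. This gives
\[
\int(g-g_T)(\nabla u,\nabla u)\le2\int\Gamma(u,u-P_Tu)\le2T\int(Lu)^2=2T\Var_\mu(h),
\]
where the second inequality follows from the spectral theorem. By Proposition \ref{P:averages} and \eqref{carleson},
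\[
\Var_\mu(h)^2=\Big(\int\Gamma(u,h)\Big)^2\le\frac3t\int(g-g_T)(\nabla u,\nabla u)\le\frac{6T}t\Var_\mu(h).
\]
\end{proof}

\section{Maximal inequalities and exponential integrability}\label{S:maximal}

This section is devoted to the heat kernel versions of \eqref{main} and \eqref{mainBE}. The first one states that a bound on $\delta_\tau$ which holds at one time, and on a small part of the manifold, spreads to most of the manifold at all later times.

\begin{theorem}\label{T:persistence}
Let $\tau,a>0$, and suppose that $\mu\{\delta_\tau\le a\}>18/a$. Then
\[
\mu\Big\{\sup_{t\ge4\tau}\delta_t>4000\,a\Big\}\le\frac5a .
\]
\end{theorem}

\begin{proof}
The hypothesis forces $a>18$. We set $\lambda=80a$. A subscript $*$ will stand for the pair $(\tau,\tau)$, and on the letters $N,K,\Sigma,h$ a single subscript $t\ge\tau$ will stand for the pair $(2\tau,t)$.

\medskip\noindent\emph{Step 1: the initial time.} On the set $\{\delta_\tau\le a\}$ we have $h_*\le\sqrt{2a/3}$ by \eqref{compare}, and $\Var_\mu(h_*)\le12$ by Theorem \ref{T:variance}. Since this set has measure larger than $18/a$, Chebyshev's inequality gives $\int h_*\le2\sqrt{2a/3}$. Therefore
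\[
15N_*\le30\Big(\int h_*\Big)^2+30\Big(h_*-\int h_*\Big)^2\le\lambda+30\Big(h_*-\int h_*\Big)^2 .
\]
If we let $G=(15N_*-\lambda)_+$, we have shown that
\begin{equation}\label{initial}
\int G\le360<\lambda,\qquad\int N_*\le\frac{8a}3+12\le4a .
\end{equation}

\medskip\noindent\emph{Step 2: a Hardy inequality.} By \eqref{compare},
\begin{equation}\label{KK}
K_t\le4\tau J_{2\tau}\le3K_* .
\end{equation}
Using \eqref{NK} twice, we infer that $N_t\le3N_*-L\Psi$, where $\Psi=\Sigma_t-3\Sigma_*$. Since $t\ge\tau$, Proposition \ref{P:averages} gives $\Gamma(\Psi)\le\frac83t(N_t+9N_*)$. For every Lipschitz function $\chi$ we thus have
\begin{align*}
\int\chi^2N_t&\le3\int\chi^2N_*+2\int\chi\,\Gamma(\chi,\Psi)\\
&\le3\int\chi^2N_*+\frac12\int\chi^2(N_t+9N_*)+\frac{16t}3\int\Gamma(\chi).
\end{align*}
Consequently,
\begin{equation}\label{hardy}
\int\chi^2N_t\le\int\chi^2(\lambda+G)+11t\int\Gamma(\chi),\qquad t\ge\tau .
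\end{equation}

\medskip\noindent\emph{Step 3: removal of $G$.} No covering lemma is at our disposal. In its place we use an obstacle problem, which is a form of the classical filling scheme, see \cite{Rost}. (Ouyang, Spector and Stockdale have recently used an obstacle problem in a similar way, to obtain dimension-free weak type bounds for Riesz transforms.) Let $w$ minimize
\[
\int\Big(\frac12\Gamma(w)+(\lambda-G)w\Big)
\]
among the nonnegative functions in $H^1(\M)$. The functional is coercive on this cone, by \eqref{initial} and the Poincar\'e inequality of $\M$. By the regularity theory of \cite[Chapter IV]{KS}, $w$ belongs to $W^{2,s}(\M)$ for all $s<\infty$, hence to $C^1(\M)$, and
\[
Lw=(\lambda-G)\mathbf 1_{\{w>0\}}\le\lambda-G\qquad\text{almost everywhere}.
\]
Since $\int Lw=0$, we find
\begin{equation}\label{wset}
\mu\{w>0\}\le\frac1\lambda\int G\le\frac9{2a}.
\end{equation}
In \eqref{hardy} we now use $G\le\lambda-Lw$, and we take $\chi=\eta e^{-\beta w}$, with $\eta$ Lipschitz and $\beta=1/(11t)$. The mixed terms cancel, and we obtain
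\[
\int\eta^2e^{-2\beta w}(N_t-2\lambda)\le\int\Big(\Gamma(\chi^2,w)+\frac1\beta\Gamma(\chi)\Big)=\int e^{-2\beta w}\Big(\frac1\beta\Gamma(\eta)-\beta\eta^2\Gamma(w)\Big).
\]
With the choice $\eta=(h_t-\sqrt{2\lambda})_+$ the integrand on the left is nonnegative, and so
\begin{equation}\label{onescale}
\int_{\{w=0\}}\big(h_t-\sqrt{2\lambda}\big)_+^2\,(h_t^2-2\lambda)\le11t\int\Gamma(h_t)\le33\int\tr Q_{2\tau,t}.
\end{equation}

\medskip\noindent\emph{Step 4: summation over the scales.} The function $w$ does not depend on $t$. We integrate \eqref{onescale} with respect to $dt/t$. By \eqref{carleson}, \eqref{KK}, \eqref{initial} and the equality $\int K_*=\int N_*$,
\begin{equation}\label{allscales}
\int_{\{w=0\}}\int_\tau^\infty\big(h_t-\sqrt{2\lambda}\big)_+^2\,(h_t^2-2\lambda)\,\frac{dt}t\,d\mu\le99\int N_*\le396\,a .
\end{equation}
Suppose that $\delta_T(x)>4000a$ for some $T\ge4\tau$. For $t\in[T/4,T/2]$ we have $t\ge\tau$ and $2\tau+t\le T$, and \eqref{compare} gives
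\[
h_t(x)^2\ge\frac43\,tI_T(x)\ge\frac{\delta_T(x)}6\ge8\lambda .
\]
At such a point the inner integral in \eqref{allscales} is at least $12\lambda^2\ln2$. The points of this kind that lie in $\{w=0\}$ therefore have measure at most $396a/(12\lambda^2\ln2)<1/(2a)$. Adding \eqref{wset}, we reach the conclusion.
\end{proof}

When the role of $a$ is played by the dimension, the obstacle problem is not needed and the estimate becomes exponential. The result is a substitute for \eqref{LYint} under the sole assumption \eqref{CD}.

\begin{theorem}\label{T:exponential}
For every $\lambda\ge0$,
\[
\mu\Big\{\sup_{t>0}\delta_t>200(n+\lambda)\Big\}\le e^{-\lambda}.
\]
\end{theorem}

\begin{proof}
We fix $\tau>0$ and write $h=h_{\tau,t}$. By \eqref{NK} and \eqref{compare} we have $h^2\le n-L\Sigma_{\tau,t}$, while Proposition \ref{P:averages} gives
\[
2\chi\,\Gamma(\chi,\Sigma_{\tau,t})\le\frac12\chi^2h^2+\frac{8t}3\Gamma(\chi).
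\]
Hence $\int\chi^2(h^2-2n)\le\frac{16}3t\int\Gamma(\chi)$ for all Lipschitz $\chi$. We also know that $t\Gamma(h)\le3\min(1,\tr Q_{\tau,t})$. Taking $\chi=\eta(h)$ we obtain
\[
\int\eta(h)^2(h^2-2n)\le16\int\eta'(h)^2\min(1,\tr Q_{\tau,t}).
\]
Let $h_1=2\sqrt n+1$, so that $h_1^2\le9n$. We choose $\eta(s)=(s-2\sqrt n)_+$ for $s\le h_1$, and $\eta(s)=e^{(s^2-h_1^2)/16}$ for $s\ge h_1$. In the first range $\eta^2(s^2-2n)\ge0$ and $|\eta'|\le1$. In the second one $16\eta'^2=s^2\eta^2/4$ and $s^2-2n\ge s^2/2$. It follows that
\[
\int_{\{h>h_1\}}h^2e^{(h^2-h_1^2)/8}\le64\int\tr Q_{\tau,t},
\]
and by \eqref{carleson},
\begin{equation}\label{expint}
\int_\M\int_0^\infty\mathbf 1_{\{h>h_1\}}h^2e^{(h^2-h_1^2)/8}\,\frac{dt}t\,d\mu\le64n .
\end{equation}
If $\delta_T(x)>200(n+\lambda)$ for some $T\ge2\tau$, then for $t\in[T/4,T/2]$ we have, as before,
\[
h(x)^2\ge\delta_T(x)/6\ge9n+8(\lambda+3).
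\]
The inner integral in \eqref{expint} is then at least $9ne^{\lambda+3}\ln2>64ne^\lambda$. Such points have measure at most $e^{-\lambda}$, and it remains to let $\tau\to0$.
\end{proof}

\section{Volume growth and persistence of the doubling condition}\label{S:doubling}

We are now in a position to establish the results announced in the introduction. Recall that $V(x,r)=\mu(B(x,r))$, and that $D(x,r)=\ln\big(V(x,2r)/V(x,r)\big)$.

\begin{theorem}\label{T:main}
Let $\M$ be a closed connected Riemannian manifold of any dimension, and let $\mu=e^{-U}\mathrm{vol}$ be a probability measure such that $\Ric+\nabla^2U\ge0$. For every $r>0$ and every $k\ge1$ one has
\[
\mu\Big\{x:\ D(x,r)\le k\ \text{ and }\ \sup_{R\ge r}D(x,R)>10^7k\Big\}\le\frac1{10k}.
\]
\end{theorem}

\begin{theorem}\label{T:BE}
Under the same assumptions, if $n$ is the dimension of $\M$, then for every $\lambda\ge0$
\[
\mu\Big\{x:\ \sup_{R>0}D(x,R)>2200(n+\lambda)\Big\}\le e^{-\lambda}.
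\]
\end{theorem}

To deduce them from Section \ref{S:maximal}, we must pass from $\delta_t(x)$ to $D(x,r)$ and back, at a single point and without using the dimension. A point with exponent $k$ at the radius $r$ has to be examined at a time of order $r^2/k$, rather than $r^2$. In the next three lemmas $x$ is fixed and omitted from the notation, and we set $\sigma_t=W(\mu^x_0,\mu^x_t)$.

\begin{lemma}\label{L:BM}
For $R\ge r$ one has $\ln\dfrac{V(R)}{V(r)}\le\Big(1+\dfrac Rr\Big)D(r)$.
\end{lemma}

\begin{proof}
Apply \eqref{BM} with $A_0=B(x,r)$, $A_1=B(x,R)$, $Z=B(x,2r)$ and $s=r/(r+R)$.
\end{proof}

\begin{lemma}\label{L:heat-volume}
Let $b\ge9$, $R>0$ and $t=R^2/(32b)$. If $\delta_t\le b$ and $\sigma_t\le R/2$, then $D(R)\le11b$.
\end{lemma}

\begin{proof}
We first show that, for all $s,\rho>0$,
\begin{equation}\label{lowervol}
\sigma_s\le\rho/2\quad\Longrightarrow\quad-\ln V(\rho)\le S_s+2\sqrt{\delta_s}+\ln2 .
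\end{equation}
Indeed, $\mu^x_s(B(x,\rho))\ge3/4$. With respect to $\mu^x_s$, the function $\ln p_s(x,\cdot)$ has mean $S_s$ and, by \eqref{poinc}, variance at most $\delta_s$. It is therefore bounded by $S_s+2\sqrt{\delta_s}$ with probability at least $3/4$. Intersecting the two events, we get $\frac12\le e^{S_s+2\sqrt{\delta_s}}V(\rho)$, which is \eqref{lowervol}.

Next, we use \eqref{HWI} with $\nu$ the normalized restriction of $\mu$ to $B(x,2R)$. This gives
\[
S_t+\ln V(2R)\le(2R+\sigma_t)\sqrt{I_t}\le\frac{5R}2\sqrt{\frac b{2t}}=10b .
\]
Adding \eqref{lowervol} with $(s,\rho)=(t,R)$, we find $D(R)\le10b+2\sqrt b+\ln2\le11b$.
\end{proof}

\begin{lemma}\label{L:volume-heat}
Let $k\ge1$, $r>0$ and $\tau=r^2/(30k)$. If $D(r)\le k$, then $\delta_\tau\le240k$ and $\sigma_\tau\le5r/2$.
\end{lemma}

\begin{proof}
Let $\nu$ be the normalized restriction of $\mu$ to $B(x,r)$, and let
\[
e(s)=\Ent(\nu)-S_s=-\ln V(r)-S_s .
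\]
By \eqref{deB}, $e$ is concave with derivative $I_s$, so that $\int_0^se(u)du\le se(s)-\frac12s^2I_s$. Since $W(\mu^x_0,\nu)\le r$, the inequality \eqref{EVI} gives
\begin{equation}\label{brezis}
W(\mu^x_s,\nu)^2+s^2I_s\le r^2+2s\,e(s).
\end{equation}
Suppose that $0<s\le\tau$ and $\sigma_s\le5r/2$. By \eqref{lowervol} with $\rho=5r$, and by Lemma \ref{L:BM},
\[
e(s)\le6k+\ln2+2\sqrt{2sI_s}.
\]
We insert this in \eqref{brezis} and use $4s\sqrt{2sI_s}\le\frac12s^2I_s+16s$. The result is
\begin{equation}\label{boot}
W(\mu^x_s,\nu)^2+\frac12s^2I_s\le r^2+2s(6k+9)\le2r^2 .
\end{equation}
In particular $\sigma_s\le(1+\sqrt2)r<5r/2$. Since $\sigma_s$ is continuous and $\sigma_0=0$, the assumption $\sigma_s\le5r/2$ must hold for all $s\le\tau$. Finally, \eqref{boot} with $s=\tau$ gives $\delta_\tau\le8r^2/\tau=240k$.
\end{proof}

We can now give the proof of Theorem \ref{T:main}.

\begin{proof}
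Let $E=\{x:D(x,r)\le k\}$, and put
\[
\tau=\frac{r^2}{30k},\qquad a=240k,\qquad b=4000a=960000\,k .
\]
If $\mu(E)\le18/a$ there is nothing to prove, because $18/a<1/(10k)$. Otherwise, Lemma \ref{L:volume-heat} shows that Theorem \ref{T:persistence} applies. There is thus a set $F$, with $\mu(F)\le5/a<1/(10k)$, outside of which $\delta_t\le b$ for all $t\ge4\tau$.

Let $x\in E\setminus F$. Since $I_t$ is nonincreasing, we have $\delta_t(x)\le4a$ for $\tau\le t\le4\tau$, and so $\delta_t(x)\le b$ for all $t\ge\tau$. By Lemma \ref{L:volume-heat} and \eqref{speed},
\[
\sigma_t\le\frac{5r}2+\sqrt{2bt},\qquad t\ge\tau .
\]
If $R\ge1100r$, the time $t=R^2/(32b)$ is larger than $\tau$, and $\sigma_t\le\frac{5r}2+\frac R4\le\frac R2$. The last line of the proof of Lemma \ref{L:heat-volume} gives
\[
D(x,R)\le10b+2\sqrt b+\ln2\le10^7k .
\]
If $r\le R\le1100r$, Lemma \ref{L:BM} gives instead
\[
D(x,R)\le\ln\frac{V(x,2R)}{V(x,r)}\le2201\,k .
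\]
\end{proof}

The proof of Theorem \ref{T:BE} is shorter.

\begin{proof}
Let $b=200(n+\lambda)$. By Theorem \ref{T:exponential}, outside a set of measure at most $e^{-\lambda}$ we have $\delta_t\le b$ for all $t>0$. At such points $\sigma_t\le\sqrt{2bt}$ by \eqref{speed}, and Lemma \ref{L:heat-volume} applies to every $R>0$.
\end{proof}

If the isometries preserving $\mu$ act transitively, the exceptional set in Theorem \ref{T:main} is empty, and $D(R)\le10^7\max(1,D(r))$ whenever $r\le R$. In general this is false, even without a weight.

\begin{example}\label{E:ellipsoid}
{\rm The ellipsoids $\{(s,z)\in\R\times\R^n:s^2+\varepsilon^{-2}|z|^2=1\}$, $n\ge2$, have positive curvature. As $\varepsilon\to0$ they collapse to the interval $[-1,1]$, and the normalized volume converges to a multiple of $(1-s^2)^{(n-1)/2}ds$. Consider in the limit the point at distance $\rho$ from an endpoint. Its doubling exponent is close to $\ln2$ for $r\ll\rho/n$, and close to $\frac{n+1}2\ln2$ for $n\rho\ll R\ll1/n$. For fixed $r$ and $R$, the same is true on the ellipsoid when $\varepsilon$ is small. Hence no bound for $D(x,R)$ in terms of $D(x,r)$ alone can hold at every point.}
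\end{example}

We close with the application to precompactness. The box distance is Gromov's distance between metric spaces endowed with a probability measure. A sequence has a convergent subsequence for it provided that, for every $\varepsilon>0$, all but finitely many of its terms contain a set of measure at least $1-\varepsilon$ whose diameter and $\varepsilon$-covering number are uniformly bounded, see \cite[Chapter 4]{Sh}.

\begin{corollary}\label{C:compact}
Let $(\M_j,\mu_j)$ satisfy the assumptions of Theorem \ref{T:main}, with diameters at most $1$ and with arbitrary dimensions. Suppose that there exist $k\ge1$ and radii $r_j\to0$ such that
\[
\mu_j\{x:D(x,r_j)\le k\}\longrightarrow1 .
\]
Then a subsequence converges for the box distance. This applies in particular whenever the dimensions are bounded, regardless of the potentials.
\end{corollary}

\begin{proof}
Given $0<\varepsilon<1$, let $k'=\max(k,1/\varepsilon)$. For $j$ large we have $r_j\le\varepsilon/2$, and Theorem \ref{T:main} provides a set $G_j$, with $\mu_j(G_j)\ge1-\varepsilon$, on which $D(x,R)\le10^7k'$ for all $R\ge\varepsilon/2$. Fix an integer $m$ with $2^{m-1}\varepsilon>1$. Then $V(x,\varepsilon/2)\ge e^{-10^7k'm}$ for $x\in G_j$, and so an $\varepsilon$-separated subset of $G_j$ has at most $e^{10^7k'm}$ points. This proves the first assertion. For the second one, it is enough to note that on each $\M_j$ the function $D(\cdot,r)$ tends uniformly to $(\dim\M_j)\ln2$ as $r\to0$.
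\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163 (2014), 1405--1490.

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{Bam} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem{BBG} F. Baudoin, M. Bonnefont and N. Garofalo, \emph{A sub-Riemannian curvature-dimension inequality, volume doubling property and the Poincar\'e inequality}, Math. Ann. 358 (2014), 833--860.

\bibitem{BG} F. Baudoin and N. Garofalo, \emph{Perelman's entropy and doubling property on Riemannian manifolds}, J. Geom. Anal. 21 (2011), 1119--1131.

\bibitem{BT} E. Breuillard and M. Tointon, \emph{Nilprogressions and groups with moderate growth}, Adv. Math. 289 (2016), 1008--1055.

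\bibitem{CK} B. Chow and R. Koirala, \emph{The Fisher metric of the Ricci flow heat kernel}, arXiv:2608.14478.

\bibitem{CN} T. Colding and A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012), 1173--1229.

\bibitem{CR} D. Cordero-Erausquin and L. Rotem, \emph{Improved log-concavity for rotationally invariant measures of symmetric convex sets}, Ann. Probab. 51 (2023), 987--1003.

\bibitem{Ge} J. Ge, \emph{Heat kernel geometry and Gromov's volume growth conjecture}, arXiv:2608.13553.

\bibitem{GM} N. Gigli and C. Mantegazza, \emph{A flow tangent to the Ricci flow via heat kernels and mass transport}, Adv. Math. 250 (2014), 74--104.

\bibitem{KS} D. Kinderlehrer and G. Stampacchia, \emph{An Introduction to Variational Inequalities and Their Applications}, Academic Press, 1980.

\bibitem{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986), 153--201.

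\bibitem{Ng} V. H. Nguyen, \emph{Dimensional variance inequalities of Brascamp-Lieb type and a local approach to dimensional Pr\'ekopa's theorem}, J. Funct. Anal. 266 (2014), 931--955.

\bibitem{Ni} L. Ni, \emph{The entropy formula for linear heat equation}, J. Geom. Anal. 14 (2004), 87--100.

\bibitem{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Rost} H. Rost, \emph{The stopping distributions of a Markov process}, Invent. Math. 14 (1971), 1--16.

\bibitem{Sh} T. Shioya, \emph{Metric Measure Geometry}, European Mathematical Society, 2016.

\bibitem{V} C. Villani, \emph{Optimal Transport, Old and New}, Springer, 2009.

\bibitem{WW} G. Wei and W. Wylie, \emph{Comparison geometry for the Bakry-Emery Ricci tensor}, J. Differential Geom. 83 (2009), 377--405.

\end{thebibliography}

\end{document}
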